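\documentclass[12pt,a4paper]{amsart}
\usepackage[in]{fullpage}
\usepackage{amssymb,parskip,enumitem}
\setlist[enumerate,1]{label=\textit{(\alph*)},noitemsep}
\numberwithin{equation}{section}\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\FF}{\mathbb F}
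\newcommand{\cC}{\mathcal C}
\newcommand{\bB}{\mathbf B}

\title{Interpolation of tensor categories\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every sequence of group representations $V$ has a limit which is a rigid abelian tensor category. We show that, in any characteristic, this limit is pre-Tannakian as soon as $V\otimes V\otimes V^*\otimes V^*$ has bounded length. Equivalently, the length of this one module bounds the length of every tensor power, independently of the group, the field and the dimension. For finite groups we determine the structure of all such sequences. Special cases are modular versions of the interpolation categories of Knop and of Harman and Snowden.
\end{abstract}
\maketitle

\section{Introduction}

Deligne's category $\Rep S_t$ \cite{De} interpolates the complex representations of the symmetric groups. It exists because the number of orbits of $S_d$ on $n$-tuples stays bounded as $d$ grows. Knop \cite{Kn1} extended the construction to regular categories, and thereby to series such as $\GL_d(\FF_q)$. The two approaches are compared in \cite{Kn2}.

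In positive characteristic these constructions need not give abelian categories. Deligne proposed to use an ultraproduct instead (see \cite{Ha1,Ha2}). This attaches a rigid abelian tensor category $\cC(G,V)$ to any sequence of groups $G_i$ with modules $V_i$ over algebraically closed fields $k_i$. The category is pre-Tannakian precisely when each mixed tensor power of $V_i$ has bounded length. This condition is hard to check, since the length of a modular representation is not bounded by the dimension of its endomorphism algebra. For instance, the permutation module of $\GL_d(\FF_p)$ on $\FF_p^d$ has boundedly many independent endomorphisms, but its length in characteristic $p$ is unbounded.

The condition has been verified for particular series. For symmetric groups and classical algebraic groups see \cite{Ha1,Ha2}. Harman and Snowden \cite{HS} treat the finite classical groups when the limit field has characteristic zero, and they ask for results on general smoothly approximable groups. Two general theorems are related to the problem. Cherlin and Hrushovski \cite{CH}, building on \cite{KLM}, show that the number of $4$-types of a finite structure controls the number of its $n$-types. Guralnick and Tiep \cite{GT} study, in any characteristic, the linear groups for which the small tensor powers have the least possible length.

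In this paper we decide when interpolation is possible, for all groups and all characteristics.

\begin{theorem}\label{thm:uniform}
There is a function $f$ with the following property. Let $k$ be an algebraically closed field, $G$ a group and $V$ a finite dimensional $kG$-module. If $V\otimes V\otimes V^*\otimes V^*$ has length at most $\ell$, then $V^{\otimes a}\otimes (V^*)^{\otimes b}$ has length at most $f(\ell,a+b)$ for all $a,b$.
\end{theorem}

The theorem reduces at once to finite groups. For these we prove more.

\begin{theorem}\label{thm:main}
For a sequence $V$ of modules for finite groups $G$, over algebraically closed fields of arbitrary characteristics $p$, the following are equivalent.
\begin{enumerate}
\item The category $\cC(G,V)$ is pre-Tannakian.
\item The length of $V\otimes V\otimes V^*\otimes V^*$ is bounded.
\item The sequence $V$ is constructible (Definition~\ref{def:constructible}).
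\end{enumerate}
\end{theorem}

Roughly speaking, constructible modules are obtained in two stages. One first takes tensor products of boundedly many modules of the following kinds: modules of bounded dimension, small modules of alternating and classical groups, and Heisenberg modules. One then induces boundedly many times, along bounded sets or along the natural geometries of alternating groups and of classical groups over bounded fields \emph{of characteristic different from $p$}.

The main difficulty is to show that these inductions have bounded length, although modular composition factors can be very small. For a single classical group this is done in Sections~\ref{sec:three} and~\ref{sec:small}. In Section~\ref{sec:tower} we pass to arbitrary groups. The key is to estimate lengths also over the kernels of the geometries, where they are unbounded but polynomial in the size of the geometry. Section~\ref{sec:prim} proves that (b) implies (c). We use the classification of finite simple groups, and we do not make $f$ explicit.

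\begin{remark}
Here is how the earlier constructions fit in. In the interpolations of \cite{Kn1}, an object $x$ of a regular category is realized by a finite $G_i$-set $P_i(x)$, compatibly with products. The subobject decomposition $[x]=\bigoplus_{u\subseteq x}[u]^*$ of \cite{Kn2} then becomes the orbit decomposition. So the number of orbits on $P_i(x)^4$ is at most the number of subobjects of $x^4$. By Corollary~\ref{cor:uniform}, the modules $k[P_i(x)]$ have a pre-Tannakian limit in all but finitely many characteristics. Corollary~\ref{cor:perm} determines the exceptions. There is none for symmetric groups. For the classical groups over a fixed field $\FF_q$, the only one is the prime dividing $q$.
\end{remark}

\section{The category $\cC(G,V)$}

Fix a non-principal ultrafilter on $\mathbb N$. Except in explicitly uniform statements, every field, group, module, set and number stands for a sequence indexed by $\mathbb N$, and assertions are meant to hold for almost all indices. The field $k$ is algebraically closed of characteristic $p\ge0$. Groups are finite, apart from a few algebraic groups, and modules are finite dimensional. A \emph{constant} does not depend on the index. A number is \emph{bounded} if it is less than some constant. Otherwise it tends to infinity.

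\begin{definition}
Let $\lambda\ge2$. A number is \emph{$\lambda$-small} if it is at most $\lambda^m$ for some constant $m$. The same word is applied to sets and modules, through their size and dimension. Two numbers have \emph{the same scale} if each is small with respect to the other.
\end{definition}

\begin{remark}
\emph{(1)} Being $2$-small means being bounded. If $\lambda'$ is not $\lambda$-small, then $\lambda<\lambda'^{\,\varepsilon}$ for every constant $\varepsilon>0$.

\emph{(2)} A quantity which is small for every choice of a point or of a composition factor is small uniformly in that choice. Indeed, one can make the worst choice at each index. We use this without comment.
\end{remark}

We write $\len A$ for the length of a module. Clearly
\[
\len A\cdot\len B\le\len(A\otimes B),\qquad \dim\Hom_G(A,B)\le\len A\cdot\len B .
\]
Restriction and induction do not decrease lengths. Restriction to a normal subgroup multiplies them by at most the index. So restriction to any subgroup of bounded index preserves boundedness. We write $A\prec B$ if no simple module occurs more often in $A$ than in $B$. This relation is compatible with tensor products, restriction and induction.

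\begin{definition}
The category $\cC(G,V)$ is the full subcategory of the ultraproduct of the categories $\Rep_kG$ whose objects are the subquotients of finite sums of objects $V^{\otimes a}\otimes(V^*)^{\otimes b}$, with $a,b$ constant.
\end{definition}

It is a rigid abelian tensor category over the ultraproduct of the fields. It is \emph{pre-Tannakian} if its objects have finite length and its morphism spaces have finite dimension. By the inequalities above, this holds if and only if $\End(V)^{\otimes n}$ has bounded length for every constant $n$. Here $\End(V)=V\otimes V^*$.

\begin{lemma}
Theorem~\ref{thm:main} implies Theorem~\ref{thm:uniform}.
\end{lemma}

\begin{proof}
Consider a single triple $(k,G,V)$ and an integer $n$. Choose bases adapted to composition series of $\End(V)^{\otimes2}$ and $\End(V)^{\otimes n}$. By Burnside's theorem there are finitely many $g_j\in G$ whose linear combinations give the matrix units on each composition factor. All these data are defined over a finitely generated subring of $k$. Reduce modulo a maximal ideal. The $g_j$ now generate a finite group, and both lengths are unchanged over the algebraic closure of the residue field. So if $f(\ell,n)$ did not exist, there would be a sequence of finite groups satisfying (b) but not (a).
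\end{proof}

\section{Three length estimates}\label{sec:three}

The estimates of this section rest on an abstract form of James's submodule theorem \cite{Ja1}.

\begin{lemma}\label{lem:sandwich}
Let $N_0,N_1$ be submodules of $M$ such that every submodule lies in $N_0$ or contains $N_1$. Then $\len M\le\len N_0+1+\len(M/N_1)$.
\end{lemma}

\begin{proof}
Apply the hypothesis to the terms of a composition series.
\end{proof}

Parts (a) and (c) of the next statement underlie \cite{Ha1,Ha2}. We give one argument for all three parts.

\begin{proposition}\label{prop:three}
Let $m$ and $q$ be constant. The following modules have bounded length.
\begin{enumerate}
\item The module $k[\{1,\dots,d\}^m]$ for $G=S_d$.
\item The module $k[E^m]$ for $G=\GL(E)$, where $E=\FF_q^d$ and $p\nmid q$.
\item The module $E^{\otimes i}\otimes(E^*)^{\otimes j}$ for $G=\GL(E)$, where $E=k^d$ and $i+j=m$.
\end{enumerate}
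\end{proposition}

\begin{proof}
We use induction on $m$ and may assume $d\ge2m$.

We start with (a) and (b). Let $X$ be the set of injective maps $\{1,\dots,m\}\to\{1,\dots,d\}$, respectively of injective linear maps $\FF_q^m\to E$. The other orbits on $m$-tuples are of the same kind for smaller $m$, so it suffices to treat $k[X]$. The group $\Pi=S_m$, respectively $\Pi=\GL_m(\FF_q)$, acts freely on the right of $X$. Hence $k[X]$ is filtered by at most $|\Pi|$ modules $M_\sigma=k[X]\otimes_{k\Pi}\sigma$ with $\sigma$ simple.

Fix $a,b\in X$ with disjoint, respectively independent, images. Let $\Sigma$ be the set of $x\in X$ whose image meets $\im a$ non-trivially. We shall find $D\in kG$ with the following properties.
\begin{itemize}[noitemsep]
\item[\textbf{D1}] The elements $D(a\pi)$, $\pi\in\Pi$, span $D\,k[X]$.
\item[\textbf{D2}] For each $\pi\in\Pi$ some $g\in G$ commutes with $D$ and satisfies $ga=a\pi$.
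\item[\textbf{D3}] $k[X]=J+k[\Sigma]$, where $J$ is the submodule generated by $D\,k[X]$.
\end{itemize}
The image $D^*$ of $D$ under $g\mapsto g^{-1}$ will have the same properties.

Granting this, $DM_\sigma$ is zero or simple under the centralizer of $D$, by \textbf{D1} and \textbf{D2}. So Lemma~\ref{lem:sandwich} applies to the largest submodule $N_0$ of $M_\sigma$ killed by $D$ and the submodule $N_1$ generated by $DM_\sigma$. Now $M_\sigma/N_1$ is a quotient of $k[X]/J$. By \textbf{D3} it is a quotient of $k[\Sigma]$ as a module for the subgroup $S_{d-m}$, respectively $\GL_{d-m}(\FF_q)$, fixing $a$. This subgroup has boundedly many orbits on $\Sigma$, each of the form $X$ with a smaller $m$. So $M_\sigma/N_1$ has bounded length. The dual of $N_0$ is the analogous quotient of $M_{\sigma^*}$ formed with $D^*$. Hence $M_\sigma$ has bounded length.

In case (a) put $D=\prod_\nu\bigl(1-(a_\nu\,b_\nu)\bigr)$. Then $Dx=0$ unless $x$ meets each pair $\{a_\nu,b_\nu\}$, which gives \textbf{D1}. For \textbf{D2} permute the pairs. If $x\notin\Sigma$, then $\prod_\nu\bigl(1-(a_\nu\,x_\nu)\bigr)x$ lies in $J$ and in $x+k[\Sigma]$. This gives \textbf{D3}.

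In case (b) choose a complement $E_1\supseteq\im b$ of $\im a$. Let $Q$ be the subgroup acting trivially on $E_1$ and on $E/E_1$. We identify it with $\Hom(\FF_q^m,E_1)$, so that $u$ sends $a$ to $a+u$. Fix a non-trivial character $\psi$ of $\FF_q$. For $\eta\in\Hom(E_1,\FF_q^m)$ put
\[
D_\eta=\sum_{u\in Q}\psi(\tr\eta u)\,[u].
\]
The $D_\eta$ with $\eta$ surjective are conjugate under $\GL(E_1)$. Let $D=D_\eta$ for some $\eta$ with $\eta b=1$. Write $x=a\pi+x_1$ with $\im x_1\subseteq E_1$. Then $u$ sends $x$ to $x+u\pi$. So $Dx=0$ if $\pi$ is singular, and otherwise $Dx$ is a multiple of $D(a\pi)$. This is \textbf{D1}. For \textbf{D2} take $g$ with $ga=a\pi$, $gb=b\pi$ and $g=1$ on $\ker\eta$.

For \textbf{D3} we use a theorem of Kov\'acs \cite{Ko}: if $p\nmid q$, then the ideal spanned by the singular matrices in the monoid algebra $k[\mathrm M_m(\FF_q)]$ has an identity element $e$. Write $1-e=\sum_t\kappa(t)[t]$. For $x\notin\Sigma$ consider
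\[
\xi=\sum_t\kappa(t)\,[a+(x-a)t]\in x+k[\Sigma].
\]
We claim that $\xi\in J$. After applying an element of $G$ which fixes $a$, we may assume $x-a=b$. Then $\xi$ is obtained by applying $\sum_t\kappa(t)[bt]\in kQ$ to $a$. Expand this element in the basis of all $D_{\eta'}$. The coefficient of $D_{\eta'}$ is $|Q|^{-1}\sum_t\kappa(t)\psi(-\tr\eta'bt)$. It vanishes if $\eta'b$ is singular, because then $[\eta'b](1-e)=0$. So only conjugates of $D$ occur, and $\xi\in J$.

We turn to (c). The length of $E^{\otimes i}$ is at most $i^i$, since all highest weights are supported on the first $i$ coordinates. So it suffices to treat $M=F(E)\otimes F'(E^*)$ for simple polynomial functors $F,F'$ of degrees $i,j$. The highest weight space of $M$ is a line. Let $N_1$ be the submodule it generates and $N_0$ the largest submodule not containing it. Contravariant duality gives $\len N_0=\len M/N_1$. By Lemma~\ref{lem:sandwich} it remains to bound the latter.

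Let $E_1$ and $E_2$ be spanned by the first $i$ and the last $j$ basis vectors. The $\GL(E_1)\times\GL(E_2)$-module $F(E_1)\otimes F'(E_2^*)$ is simple \cite[Ch.~6]{Gr}, so it lies in $N_1$. By conjugation, $N_1$ contains $F(P)\otimes F'(R)$ whenever $P\subseteq E$ and $R\subseteq E^*$ are orthogonal to each other and have dimensions $i$ and $j$.

Write $E=E_1\oplus E'$. Any two subspaces $P'\subseteq E'$ and $R'\subseteq E'^*$ of these dimensions are the projections of such a pair. Indeed, take for $P$ the graph of an isomorphism $P'\to E_1$, and extend the forms in $R'$ so that they vanish on $P$. The spaces $F(P')\otimes F'(R')$ span $F(E')\otimes F'(E'^*)$. Hence the projection $M\to F(E')\otimes F'(E'^*)$ is surjective on $N_1$, and $M/N_1$ is a $\GL(E')$-quotient of its kernel. This kernel is a subquotient of a bounded sum of mixed tensor powers of $E'$ of degree less than $m$. We conclude by induction.
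\end{proof}

By a \emph{twist} of the natural module of a classical group we mean a Frobenius twist of that module or of its dual.

\begin{corollary}\label{cor:defining}
Consider a finite quasisimple classical group over any field of characteristic $p$. A tensor product of boundedly many twists of its natural module has bounded length.
\end{corollary}

\begin{proof}
We may assume that the dimension is unbounded. By restricting to a Levi subgroup, we may assume that the group is $\SL_d(\FF_{p^f})$. For a dominant weight $\mu=\sum a_i\omega_i$ put $|\mu|=\sum a_i\min(i,d-i)$. The highest weights in a mixed tensor power of degree $m$ satisfy $|\mu|\le m$. Conversely, $L(\mu)$ occurs in a mixed tensor power of degree $|\mu|$.

Use induction on the number $m$ of factors, and collect them according to their Frobenius twist. By Proposition~\ref{prop:three}(c), the module is filtered by boundedly many modules $\bigotimes_{\nu=0}^{f-1}L(\mu_\nu)^{(\nu)}$ with $\sum|\mu_\nu|\le m$. If all $\mu_\nu$ are restricted, such a module is simple \cite{St}. Otherwise Steinberg's tensor product theorem rewrites it as a product of twists of modules $L(\mu'_\nu)$ with $\sum|\mu'_\nu|<m$, and the induction hypothesis applies.
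\end{proof}

\section{The small modules of a classical group}\label{sec:small}

\begin{definition}
A \emph{basic group} $\Omega$ with \emph{natural set} $Y$ is one of the following, with $d$ unbounded.
\begin{enumerate}
\item The double cover of the alternating group of $Y=\{1,\dots,d\}$.
\item One of $\SL(U)$, $\SU(U)$, $\Sp(U)$, $\mathrm{Spin}(U)$, where $Y=U$ is a $d$-dimensional space over a constant finite field of characteristic different from $p$. In characteristic $2$ we exclude $\Sp(U)$ and the orthogonal groups of odd dimension.
\end{enumerate}
A \emph{standard subgroup} $\Omega'$ is the basic group of a subset with bounded complement, respectively of a non-degenerate subspace $U'$ of bounded codimension. For $\SL(U)$ it is the group $\SL(U')$ acting trivially on a chosen complement of bounded dimension.
\end{definition}

For a basic group, small means $|Y|$-small. We use the following known facts. See \cite[Ch.~4 and 5]{KL}, \cite{LS}, \cite{Li} and \cite[Thm.~5.2A]{DM}.
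\begin{itemize}[noitemsep]
\item[\textbf{F1}] The group $\Omega$ is quasisimple with trivial Schur multiplier.
\item[\textbf{F2}] Proper subgroups have index at least $|Y|^{1/4}$. This holds for classical groups of large dimension over all finite fields.
\item[\textbf{F3}] Modules with non-trivial action have dimension at least $|Y|^{1/4}$.
\item[\textbf{F4}] A maximal subgroup of small index is the stabilizer of a bounded subset, or of a subspace of bounded dimension or codimension. In particular it contains a standard subgroup.
\end{itemize}

\begin{lemma}\label{lem:index}
Every subgroup $K$ of small index in $\Omega$ contains a standard subgroup. Moreover, $K$ has boundedly many orbits on every small transitive $\Omega$-set.
\end{lemma}

\begin{proof}
Let $[\Omega:K]\le|Y|^{m/5}$ and use induction on $m$. If $K$ is proper, it lies in a maximal subgroup $K_1$, which contains a standard subgroup $\Omega'$. Then
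\[
[\Omega':K\cap\Omega']\le[K_1:K]\le|Y|^{m/5-1/4}\le|Y'|^{(m-1)/5}.
\]
This proves the first assertion. For the second it suffices to bound $|\Omega'\backslash\Omega/\Omega'|$. Now $\Omega/\Omega'$ is an orbit of bounded tuples of points, or of vectors and linear forms. So the claim follows from Witt's theorem.
\end{proof}

If $\Omega$ is $\Sp(U)$ or $\SU(U)$, then each non-linear simple module of the Heisenberg group of $U$ has dimension $|U|^{1/2}$ and extends to the semidirect product with $\Omega$ \cite{Ge}. This gives boundedly many \emph{Weil modules} $\omega$ of $\Omega$. The modules $\omega\otimes\omega^*$ and $k[U]$ have the same composition factors. The restriction of $\omega$ to a standard subgroup is a bounded multiple of the corresponding Weil module.

Let $\bB$ be the sum of $k[Y]$ and of the Weil modules, if there are any. Let $\bB'$ be the analogue for a standard subgroup $\Omega'$. The Fourier transform gives $k[U^*]\cong k[U]$. So for some constant $c$ we have
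\begin{equation}\label{eq:B}
\bB'\prec\bB|_{\Omega'}\prec\bB'^{\oplus c},\qquad
\Ind_{\Omega'}^\Omega\bB'^{\otimes m}\prec\bB^{\otimes m}\otimes k[\Omega/\Omega']\prec\bB^{\otimes(m+c)}.
\end{equation}

Part (b) of the next statement is known for symmetric groups \cite{Ja2} and belongs to the theory of character levels when $p=0$ (see \cite{GLT}). The proof iterates the method of \cite{LS}.

\begin{proposition}\label{prop:B}
\begin{enumerate}
\item For constant $m$, the module $\bB^{\otimes m}$ has bounded length.
\item Every small simple $\Omega$-module occurs in $\bB^{\otimes m}$ for some constant $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) If $A$ is a tensor product of summands of $\bB$, then $A\otimes A^*\prec k[Y^n]$ for a constant $n$. So it suffices to treat $k[Y^n]$. The alternating case follows from Proposition~\ref{prop:three}(a). In the classical case restrict to the subgroup $\SL(E)$, where $E=U$ or $E$ is a maximal totally singular subspace. By the Fourier transform, $k[U]$ becomes a bounded multiple of $k[E]$ or of $k[E^2]$. Now use Proposition~\ref{prop:three}(b).

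(b) We claim that every non-zero small module $L$ has, for some standard $\Omega'$ and some constant $m$, a non-zero $\Omega'$-submodule $A\prec\bB'^{\otimes m}$. If $L$ is simple, it is then a quotient of $\Ind_{\Omega'}^\Omega A$, and \eqref{eq:B} finishes the proof.

In the alternating case choose $s\in\{3,5\}$ with $s\ne p$. The odd order lifts of $e=\lfloor d/s\rfloor$ disjoint $s$-cycles generate a group $(\mathbb Z/s)^e$. Among its characters in $L$ choose one whose support has maximal size $j$. Permuting and inverting the cycles shows that $\dim L\ge\max\bigl(\binom ej,2^{j-1}\bigr)$. So $j$ is bounded. Let $A$ be the corresponding joint eigenspace of the $j$ cycles in the support. It is stable under the standard subgroup $\Omega'$ on the remaining points. By maximality, the other cycles act trivially on $A$. Hence so does $\Omega'$.

In the classical case let $\dim L\le|Y|^{n/5}$ and use induction on $n$. Let $Q$ be the unipotent radical of the stabilizer of a singular line, and let $\Omega'$ be the standard subgroup in its Levi factor. The order of $Q$ is invertible in $k$. If $Q$ acts trivially, then so does $\Omega$, and we are done. Otherwise let $\tau$ be a non-trivial simple $Q$-submodule.

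Suppose $\dim\tau=1$. The stabilizer of $\tau$ in $\Omega'$ is proper and has small index. By Lemma~\ref{lem:index} and \textbf{F2}, the $\tau$-eigenspace is a module for a standard subgroup, of dimension at most $\dim L/|Y'|^{1/4}$. The induction hypothesis applies to it.

Suppose $\dim\tau>1$. Then $Q$ is the Heisenberg group of $U'$. As an $\Omega'$-module, the $\tau$-isotypic part is $\omega\otimes L'$ with $\omega$ a Weil module and $\dim L'\le\dim L/|Y'|^{1/2}$. The induction hypothesis applies to $L'$, and the claim follows for $L$.
\end{proof}

Clifford theory will lead us to arbitrary subgroups of small index. So we widen the class of groups.

\begin{definition}
A group $P$ is \emph{of type $\lambda$} if there are a basic group $\Omega$ with $|Y|$ of the same scale as $\lambda$, a constant $r$, and a homomorphism $\Omega^r\to P$ whose image $S$ has $\lambda$-small index and boundedly many double cosets. We call $S$ a \emph{core} of $P$.
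\end{definition}

\begin{remark}\label{rem:type}
\emph{(1)} Every subgroup $K$ of $\lambda$-small index contains a core of $P$. Indeed, it contains the image $S'$ of some $(\Omega')^r$. Applying Lemma~\ref{lem:index} to the $S$-orbits on $P/S$, and then to those on $P/S'$, bounds $|S'\backslash P/S'|$. So $K$ is of type $\lambda$ and has boundedly many orbits on each $\lambda$-small transitive $P$-set.

\emph{(2)} By \textbf{F2}, proper subgroups of a core have index at least $\lambda^\varepsilon$ for a constant $\varepsilon>0$.

\emph{(3)} If $q$ is constant and even, and $p\ne2$, then $\Sp_d(\FF_q)$ is of type $q^d$. A core is $\Omega_d^+(\FF_q)$, which has boundedly many orbits on the quadratic forms with the given polarization.
\end{remark}

\begin{lemma}\label{lem:projective}
Let $P$ be of type $\lambda$, let $K$ be a subgroup of $\lambda$-small index, and let $\alpha$ be a $2$-cocycle on $P$ with values in $k^\times$. If $\sigma$ is a $\lambda$-small simple $\alpha$-projective $K$-module, then $\Ind_K^P\sigma$ has bounded length.
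\end{lemma}

\begin{proof}
First let $S_1$ have small index in $\Omega^r$. We claim that restriction from $\Omega^r$ to $S_1$, and induction from $S_1$ to $\Omega^r$, send small simple modules to modules of bounded length. Indeed, $S_1$ contains some $(\Omega')^r$. Every simple $S_1$-module is a quotient of the module induced from one of its simple $(\Omega')^r$-submodules. So we may assume $S_1=(\Omega')^r$, and then $r=1$. The claim now follows from Proposition~\ref{prop:B} and \eqref{eq:B}.

Choose a core $S\subseteq K$. By \textbf{F1}, the pull-back of $\alpha$ to $\Omega^r$ is a coboundary. So the claim holds for $\alpha$-projective modules of $S$ and of its conjugates. If $A$ is a simple $S$-submodule of $\sigma$, then $\Ind_K^P\sigma$ is a quotient of $\Ind_S^PA$. By Mackey's formula, the restriction of the latter to $S$ is a bounded sum of modules $\Ind_{S\cap gSg^{-1}}^S gA$. Each intersection has small index in $S$ and in $gSg^{-1}$. So each summand has bounded length.
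\end{proof}

From this we obtain the estimate on which the next section depends.

\begin{proposition}\label{prop:clifford}
Let $N$ be a normal subgroup of $H$ such that $H/N$ is of type $\lambda$. Let $K\supseteq N$ have $\lambda$-small index in $H$. Let $\rho$ be a simple $K$-module such that $\len(\rho|_N)$ is $\lambda$-small. Then $\Ind_K^H\rho$ has bounded length.
\end{proposition}

\begin{proof}
Let $\tau$ be a simple $N$-submodule of $\rho$, with inertia groups $K_\tau\subseteq H_\tau$. Extend $\tau$ to a projective representation $\tilde\tau$ of $H_\tau$. By Clifford theory, $\rho=\Ind_{K_\tau}^K(\tilde\tau\otimes\sigma)$ for a simple projective representation $\sigma$ of $K_\tau/N$. The number $[K:K_\tau]\dim\sigma=\len(\rho|_N)$ is $\lambda$-small. So $H_\tau/N$ is of type $\lambda$, and $\Ind_{K_\tau}^{H_\tau}\sigma$ has bounded length by Lemma~\ref{lem:projective}. Finally,
\[
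\Ind_K^H\rho=\Ind_{H_\tau}^H\bigl(\tilde\tau\otimes\Ind_{K_\tau}^{H_\tau}\sigma\bigr),
\]
and the exact functor $\Ind_{H_\tau}^H(\tilde\tau\otimes-)$ preserves simplicity.
\end{proof}

\section{The tower construction}\label{sec:tower}

If $H$ acts on a set $X$, then $H^X$ denotes the induced permutation group. A \emph{monomial module over $X$} is a direct sum of lines indexed by $X$ and permuted accordingly.

\begin{definition}\label{def:constructible}
An $H$-set $X$ is a \emph{geometry} if it is bounded, or if $H^X$ is of type $|X|$ and has boundedly many orbits. A projective representation $W$ of $H$ is \emph{elementary} if one of the following holds.
\begin{itemize}[noitemsep]
\item[\textbf{E0}] The dimension of $W$ is bounded.
\item[\textbf{E1}] $\End(W)\prec M$ for a monomial module $M$ over a geometry.
\item[\textbf{E2}] The image of $H$ in $\PGL(W)$ is almost simple. Its socle $T$ is a classical group in characteristic $p$, with natural module $U$ of unbounded dimension. Over the covering group of $T$ we have $\End(W)\prec M$, where $M$ is a bounded sum of tensor products of boundedly many twists of $U$.
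\end{itemize}
A $G$-module $V$ is \emph{constructible} if $V\prec V_1\oplus\dots\oplus V_s$ with $s$ bounded and each $V_j$ of the following form. There is a chain $G=H_0\supseteq\dots\supseteq H_h=H$ of bounded length in which each $H_{\nu-1}/H_\nu$ is a geometry for $H_{\nu-1}$. The module $V_j$ is induced from an $H$-module which is a tensor product of boundedly many elementary representations.
\end{definition}

Let $V$ be constructible. Our aim is to prove that $\cC(G,V)$ is pre-Tannakian.

The data define a rooted tree of bounded height on which $G$ acts. For each $j$ we take the cosets in the sets $G/H_\nu$ as vertices, and we identify the $s$ roots. To each vertex $gH$ we attach the conjugates by $g$ of the elementary representations. We also give it, as children, the translates by $g$ of the geometries occurring in \textbf{E1}. So the children of any vertex $z$ fall into boundedly many geometries for $G_z$, which we call the \emph{fibres} at $z$.

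A \emph{subtree} $\Theta$ will always be of bounded size and contain the root. Let $F$ be a set of fibres at vertices of $\Theta$. Then $G(\Theta,F)$ denotes the subgroup fixing $\Theta$ and all fibres in $F$ pointwise. We put $G(\Theta)=G(\Theta,\varnothing)$.

We need two observations on sections of groups.
\begin{itemize}
\item[\textbf{S1}] A non-trivial section of $\Sym(Z)$ has a proper subgroup of index at most $|Z|$. To see this, follow a chain of point stabilizers until its image in the section becomes proper.
\item[\textbf{S2}] If a simple classical group $T$ of dimension $d$ is a section of a finite subgroup of $\GL_e(k)$, then $d/e$ is bounded. Indeed, let $s\in\{3,5\}$ differ from $p$. Finite $s$-subgroups of $\GL_e(k)$ are monomial, hence generated by $2e$ elements. On the other hand, $T$ has an alternating section of degree at least $d/2-2$, and hence an elementary abelian $s$-section of rank at least $d/10-2$.
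\end{itemize}

The next lemma plays the role of stable embeddedness in \cite{CH}.

\begin{lemma}\label{lem:goursat}
Let $K=G(\Theta,F)$, where the fibres in $F$ are $\lambda$-small, and let $z\in\Theta$.
\begin{enumerate}
\item Let $Z$ be a fibre at $z$ which is not $\lambda$-small. Then $K^Z$ has $|Z|$-small index in $G_z^Z$. In particular, $K^Z$ is of type $|Z|$ and has boundedly many orbits.
\item Let $W$ be a representation of kind {\rm\textbf{E2}} attached to $z$, such that $\dim U$ is not $\lambda$-small. Then the image of $K$ in $\PGL(W)$ contains $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) First let $F=\varnothing$ and use induction on $|\Theta|$, for all $z$ and all unbounded $Z$ at once. If $\Theta$ is the path from the root to $z$, then $K=G_z$. Otherwise $\Theta$ has a leaf $x$ off this path. Let $X$ be the fibre containing $x$ and put $H=G(\Theta\setminus\{x\})$, so that $K=H_x$. We must show that $[H^Z:K^Z]$ is $|Z|$-small.

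This is clear if $X$ is $|Z|$-small, so assume it is not. By induction, $H^X$ contains a core $S$ of the group induced on $X$ by the stabilizer of its parent. Let $N$ be the kernel of $H$ on $Z$. Then $S/(S\cap N^X)$ is a section of $\Sym(Z)$. It is trivial by \textbf{S1} and Remark~\ref{rem:type}(2). So $N$ has boundedly many orbits on $X$. Hence $[H^Z:K^Z]=[H:H_xN]$ is bounded.

For general $F$, choose a core $S$ of $G_z^Z$ inside $G(\Theta)^Z$. The group $K$ is the kernel of $G(\Theta)$ on a $\lambda$-small set. So the same argument gives $S\subseteq K^Z$.

(b) Pass from $G_z$ to $K$ by adding first the vertices and then the fibres, one at a time. Each step replaces a group $H$ by a subgroup containing the kernel $N$ of $H$ on some fibre $X$. By (a), either $X$ is $\lambda$-small or $H^X$ is of type $|X|$. Suppose that the image $\Gamma$ of $H$ contains $T$, while that of $N$ does not. Since $\Gamma$ is almost simple, the image of $N$ is trivial. So $\Gamma$ is a quotient of $H^X$. By \textbf{S2}, $X$ is not $\lambda$-small.

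Let $\bar S$ be the image in $\Gamma$ of a core of $H^X$. It is perfect, so it lies in $T$. It has boundedly many double cosets, so it is non-trivial. Its projective action on $U$ and \textbf{F3} give $\dim U\ge|X|^\varepsilon$ for a constant $\varepsilon>0$. Moreover $\bar S\ne T$, because $T$ is not a quotient of a basic group. So $[T:\bar S]\ge2^{\dim U/4}$ by \textbf{F2}. But this index is $|X|$-small, a contradiction.
\end{proof}

Taking $\lambda=2$ in (a), we see that each $G(\Theta)$ has boundedly many orbits on tuples of vertices of any constant length.

Bounded length is too weak a property to be carried up the tree. We strengthen it as follows.

\begin{definition}
A $G(\Theta)$-module $M$ is \emph{tame} if its length over $G(\Theta',F)$ is $\lambda$-small for every $\lambda\ge2$, every subtree $\Theta'\supseteq\Theta$, and every set $F$ of $\lambda$-small fibres at vertices of $\Theta'$.
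\end{definition}

Tameness is preserved by conjugation and bounded sums, and it descends along $\prec$. If $M\otimes M^*$ is tame, then so is $M$.

\begin{lemma}\label{lem:base}
Let $M$ be the tensor product of a one-dimensional $G(\Theta)$-module and boundedly many modules $\End(W)$, where each $W$ is of kind {\rm\textbf{E0}} or {\rm\textbf{E2}} and is attached to a vertex of $\Theta$. Then $M$ is tame.
\end{lemma}

\begin{proof}
Let $\lambda$ and $K=G(\Theta',F)$ be given. Write $M=M_0\otimes M_1$, where $M_1$ collects the factors of kind \textbf{E2} for which $\dim U$ is not $\lambda$-small. Then $M_0$ is $\lambda$-small. Let $N$ be the kernel of $K$ on $M_0$. By Lemma~\ref{lem:goursat}(b) and \textbf{S2}, the image of $N$ on each factor of $M_1$ contains the socle $T$.

The last term of the derived series of $N$ therefore acts through a subdirect product of these socles. This is a direct product of diagonally embedded simple groups. Over it, $M_1$ is an outer tensor product of modules whose length is bounded by Corollary~\ref{cor:defining}. So the length of $M$ over $K$ is at most a constant times $\dim M_0$.
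\end{proof}

\begin{lemma}\label{lem:induce}
Let $\Theta\subseteq\Theta_1$ be subtrees. Induction from $G(\Theta_1)$ to $G(\Theta)$ preserves tameness.
\end{lemma}

\begin{proof}
We may assume $\Theta_1=\Theta\cup\{x_0\}$. Let $X$ be the fibre containing $x_0$. The induced module is $M=\bigoplus_xM_x$, where $x$ runs through the $G(\Theta)$-orbit of $x_0$ and $M_x$ is a tame $G(\Theta\cup\{x\})$-module. Let $\lambda$ and $K=G(\Theta',F)$ be given. For every $x$, the kernel of $K$ on $X$ is
\[
N=G(\Theta'\cup\{x\},F\cup\{X\}).
\]
If $X$ is $\lambda$-small, then each $M_x$ has $\lambda$-small length over $N$. The same then holds for $M$ over $N$, and hence over $K$.

Otherwise $K/N$ is of type $|X|$ and has boundedly many orbits on $X$, by Lemma~\ref{lem:goursat}(a). So $M$ is a bounded sum of modules $\Ind_{K_x}^KM_x$. We now use the tameness of $M_x$ twice. At the scale $\lambda$, it says that the number of composition factors $\rho$ of $M_x$ over $K_x$ is $\lambda$-small. At the scale $|X|$, it says that each $\len(\rho|_N)$ is $|X|$-small. By Proposition~\ref{prop:clifford}, each $\Ind_{K_x}^K\rho$ has bounded length. So the length of $M$ over $K$ is $\lambda$-small.
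\end{proof}

\begin{proposition}\label{prop:ca}
If $V$ is constructible, then $\cC(G,V)$ is pre-Tannakian.
\end{proposition}

\begin{proof}
Consider a tensor product of boundedly many of the $V_j$ and their duals. It is a bounded sum of modules $\Ind_{G(\Theta)}^GM$, one for each orbit on the relevant tuples of vertices. Here $M\otimes M^*$ is a tensor product of boundedly many modules $\End(W)$, with $W$ elementary and attached to a vertex of $\Theta$.

Replace each factor of kind \textbf{E1} by its monomial module. The result is a bounded sum of modules induced from groups $G(\Theta_1)$, and the inducing modules are as in Lemma~\ref{lem:base}. By Lemma~\ref{lem:induce}, $M\otimes M^*$ is tame. Hence $M$ is tame, and so is $\Ind_{G(\Theta)}^GM$. Taking $\lambda=2$ shows that it has bounded length.
\end{proof}

\section{The primitive decomposition}\label{sec:prim}

In this section we prove the implication (b)$\Rightarrow$(c) of Theorem~\ref{thm:main}. The reduction to primitive groups is the usual one; compare \cite{GT}. The following lemma lets us avoid any classification of modular representations of small degree.

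\begin{lemma}\label{lem:burnside}
Let $W$ be a projective representation with $\len\End(W)\le m$. Let $D\subseteq\End(W)$ be a submodule which contains $1$ and generates the algebra. Then $\End(W)$ is a quotient of $D^{\otimes m}$.
\end{lemma}

\begin{proof}
The submodules $D\subseteq D^2\subseteq\cdots$ increase strictly until they reach $\End(W)$.
\end{proof}

In the next two lemmas, $\Gamma\subseteq\PGL(W)$ is almost simple, and its socle $T$ has unbounded order and acts irreducibly. If $T$ is of Lie type over $\FF_q$, then $\Gamma_1$ denotes the normal subgroup of $\Gamma$ consisting of inner-diagonal automorphisms. Its index is at most $6\log_2q$.

\begin{lemma}\label{lem:definingW}
Suppose that $T$ is of Lie type in characteristic $p$ and that $\len\End(W)$ is bounded. Then $W$ is of kind {\rm\textbf{E0}} or {\rm\textbf{E2}}.
\end{lemma}

\begin{proof}
Let $q=p^f$, and let $\mathbf G$ be the simply connected algebraic group belonging to $T$. For $p=2$ we use type $C$ rather than type $B$. By \cite{St}, $W$ is the restriction of a $\mathbf G$-module $\bigotimes_{\nu=0}^{f-1}L(\mu_\nu)^{(\nu)}$ with restricted weights $\mu_\nu$. These are unique, provided that for Suzuki and Ree groups they are supported on the short simple roots.

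Let $s$ of them be non-zero. The group $\Gamma/\Gamma_1$ fixes the isomorphism class of $W$, and field automorphisms shift $\nu$ cyclically. So $[\Gamma:\Gamma_1]\le6s$. The group $\Gamma_1$ acts on $\End(W)$ through the adjoint group of $\mathbf G$. Hence
\[
2^s\le\len_{\mathbf G}\End(W)\le\len_{\Gamma_1}\End(W)\le6s\,\len_\Gamma\End(W).
\]
So $s$ and $\len_{\mathbf G}\End(W)$ are bounded. The Lie algebra $\mathfrak g$ acts irreducibly on each $L(\mu_\nu)$, by Curtis's theorem (see \cite{St}). By Lemma~\ref{lem:burnside}, $\End L(\mu_\nu)$ is a quotient of a bounded tensor power of $k\oplus\mathfrak g$. If the rank is bounded, this gives \textbf{E0}. Otherwise $\mathbf G$ is classical and $k\oplus\mathfrak g\prec(U\otimes U^*)^{\oplus2}$, which gives \textbf{E2}.
\end{proof}

\begin{lemma}\label{lem:crossW}
Suppose that $T$ is not of Lie type in characteristic $p$ and that $\len\End(W)^{\otimes2}$ is at most a constant $\ell$. Then $T$ is alternating, or classical over a field whose order is bounded in terms of $\ell$. Moreover, $W$ is of kind {\rm\textbf{E1}}.
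\end{lemma}

\begin{proof}
Let $T$ be of Lie type over $\FF_q$. We first bound $q$. We have $(\dim W)^4\le\ell\,|\Gamma|^{1/2}$. For the types ${}^2B_2$, ${}^2G_2$, ${}^2F_4$, the lower bounds of \cite{LS} for $\dim W$ have the orders $q^{3/2}$, $q^2$, $q^{11/2}$, while $|T|$ is at most $q^5$, $q^7$, $q^{26}$. This settles these types.

In the other cases let $R\cong\FF_q$ be the highest root subgroup. Its normalizer in $\Gamma_1$ is a parabolic subgroup $P=QL$. The number of its double cosets is at most an absolute constant $c$, since the Weyl group has boundedly many orbits on pairs of roots. The centralizer $P'$ of $R$ in $P$ contains $Q$, and $P/P'$ is abelian. Let $z$ be the value of the coroot of the highest root at a generator $\zeta$ of $\FF_q^\times$. It is central in $L$ and acts on $R$ by $\zeta^2$.

Lift $R$ to a unipotent subgroup of the covering group. The projections onto the $R$-eigenspaces of $W$ lie in $\End(W)^{P'}$. They are linearly independent, and $z$ permutes them with an orbit of length at least $(q-1)/2$. So the minimal polynomial of $z$ on $\End(W)^{P'}$ has at least this degree.

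On the other hand, let $A$ be a simple $\Gamma_1$-module with $A^{P'}\ne0$. It is a quotient of $\Ind_P^{\Gamma_1}\chi$ for a character $\chi$ of $P/P'$. Since $|Q|$ is invertible in $k$, the space $A^Q$ is a quotient of $(\Ind_P^{\Gamma_1}\chi)^Q$. On the part of the latter belonging to the double coset $PwP=QLwP$, the element $z$ acts by the scalar $\chi(w^{-1}zw)$. So $z$ satisfies a polynomial of degree $c$ on $A^{P'}$. Applying this to a composition series gives
\[
(q-1)/2\le c\,\len_{\Gamma_1}\End(W)\le6c\,\ell\log_2q ,
\]
which bounds $q$.

Since $|T|$ is unbounded, $T$ is alternating or classical of unbounded dimension, and $[\Gamma:T]$ is bounded. Let $C$ consist of $1$ and the $\Gamma$-conjugates of a $3$-cycle, respectively of a long root element. Then $C$ has the same scale as the natural set of $T$. So $C^\ell$ is a geometry, by Remark~\ref{rem:type}. The lines in $\End(W)$ which represent the elements of $C$ generate this algebra. By Lemma~\ref{lem:burnside}, $\End(W)$ is a quotient of a monomial module over $C^\ell$.
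\end{proof}

For permutation groups we quote the following result. It was proved with $5$-tuples by Kantor, Liebeck and Macpherson \cite{KLM} and sharpened to $4$-tuples in \cite{Ma}.

\begin{theorem}\label{thm:KLM}
For every $\ell$ there is $c$ such that every primitive permutation group $P$ on a finite set $X$, with $|X|>c$ and at most $\ell$ orbits on $X^4$, satisfies one of the following.
\begin{enumerate}
\item The socle is $T^r$ with $r\le c$, where $T$ is alternating, or classical over a field of order at most $c$. The set $X$ is the $r$-th power of an orbit of $T$ on subsets of size at most $c$, or on subspaces or pairs of subspaces of dimension or codimension at most $c$. Symplectic groups in characteristic $2$ may be viewed as orthogonal groups here.
\item $P=X\rtimes P_0$ is affine. The group $P_0$ has a subgroup of index at most $c$ which is a central product of at most $c$ copies of a quasisimple classical group over a field of order at most $c$. The space $X$ is a sum of at most $c$ twists of natural modules of the factors.
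\end{enumerate}
\end{theorem}

A sequence of such groups is called \emph{bad} if $|X|$ is unbounded and a classical group in characteristic $p$ occurs. If it is not bad, then $X$ is a geometry for $P$, and in case (b) also for $P_0$.

\begin{lemma}\label{lem:primitive}
Let $P$ be primitive on $X$, with $\len k[X^2]$ bounded. Then $P$ has boundedly many orbits on $X^4$ and is not bad.
\end{lemma}

\begin{proof}
The number of orbits on $X^4$ is $\dim\End_P k[X^2]$, so it is bounded. Suppose that $P$ is bad. In case (b), $X$ is an elementary abelian $p$-group of unbounded rank. The powers of the augmentation ideal of $k[X]$ then form a chain of submodules of unbounded length, which is impossible.

In case (a) let $d$ be the dimension of the natural module of $T$. The socle has bounded index. Over it, $k[X]$ has boundedly many composition factors $L_1\boxtimes\dots\boxtimes L_r$, and each $\End(L_j)$ has bounded length. By Lemma~\ref{lem:definingW}, each $L_j$ is $d$-small. So $X$ is $d$-small, contradicting \textbf{F2}.
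\end{proof}

Together with Proposition~\ref{prop:ca}, the next statement completes the proof of Theorem~\ref{thm:main}, since (a)$\Rightarrow$(b) is trivial.

\begin{proposition}\label{prop:bc}
If $\End(V)^{\otimes2}$ has bounded length, then $V$ is constructible.
\end{proposition}

\begin{proof}
There are boundedly many composition factors, and they inherit the hypothesis. So let $V$ be simple, and write $V=\Ind_H^GW$ with $H$ minimal. Then
\[
k[G/H]\subseteq\Ind_H^G\End(W)\subseteq\End(V),\qquad
\Ind_H^G\bigl(\End(W)^{\otimes2}\bigr)\subseteq\End(V)^{\otimes2}.
\]
Choose a maximal chain $G=H_0\supset\dots\supset H_h=H$. The modules $k[G/H_\nu]$ form a strictly increasing chain in $k[G/H]$, so $h$ is bounded. For $X=H_{\nu-1}/H_\nu$, the module $\Ind_{H_{\nu-1}}^Gk[X^2]$ embeds into $k[(G/H)^2]$. By Lemma~\ref{lem:primitive}, $X$ is a geometry.

The $H$-module $\End(W)^{\otimes2}$ has bounded length. Write $W$ as a tensor product of tensor indecomposable projective representations $W_j$ of dimension greater than $1$. (If $\dim W=1$ there is nothing to prove.) Their number is bounded, because $\len\End(W_j)\ge2$. By the minimality of $H$, none of them is induced from a proper subgroup. Let $\Gamma$ be the image of $H$ in $\PGL(W_j)$, and let $N$ be a minimal normal subgroup of $\Gamma$. By Clifford theory, $N$ acts irreducibly.

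Suppose that $N$ is abelian. Then $p\nmid|N|$, and $\End(W_j)$ is the direct sum of the lines representing the elements of $N$. So it is monomial over $N$. Consider the invariant form $\tr(a_1a_2a_3a_4)$ on $\End(W_j)^{\otimes4}$. It is non-zero on the summand belonging to any $\Gamma$-orbit of quadruples with product $1$. Hence the number of orbits on $N^3$ is at most $\dim\End_\Gamma\bigl(\End(W_j)^{\otimes2}\bigr)$, which is bounded. So Theorem~\ref{thm:KLM} applies to the primitive group $N\rtimes\Gamma^N$, and this group is not bad. Thus $N$ is a geometry and $W_j$ is of kind \textbf{E1}.

Otherwise $N=T^r$ with $T$ simple and non-abelian. Then $\End(W_j)$ is the tensor product of $r$ matrix algebras, which are permuted by $\Gamma$. The spans of the products of at most $\nu$ of these algebras form a strictly increasing chain of submodules. So $r$ is bounded. Over a subgroup of $H$ of bounded index, $W_j$ is therefore a tensor product of $r$ projective representations. Each has almost simple image, with socle $T$ acting irreducibly. If $|T|$ is bounded, they are of kind \textbf{E0}. If not, they are elementary by Lemmas~\ref{lem:definingW} and~\ref{lem:crossW}.

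So $W$ is a bounded tensor product of elementary representations over a subgroup $H'$ of bounded index in $H$. Add $H'$ to the chain and note that $V\prec\Ind_{H'}^GW$.
\end{proof}

\section{A criterion for permutation groups}

Let $G$ act on $X$. For each orbit $G/H$ choose a maximal chain $G=H_0\supset\dots\supset H_h=H$. The groups induced by $H_{\nu-1}$ on $H_{\nu-1}/H_\nu$ are the \emph{primitive components}. If $G$ has at most $\ell$ orbits on $X^4$, then $h\le\ell$, and each component has at most $\ell$ orbits on $4$-tuples.

\begin{corollary}\label{cor:perm}
The category $\cC(G,k[X])$ is pre-Tannakian if and only if $G$ has boundedly many orbits on $X^4$ and no primitive component is bad.
\end{corollary}

\begin{proof}
If the conditions hold, then $k[X]$ is constructible. Conversely, let $\len k[X^2]$ be bounded. This bounds the number of orbits on $X^4$, and Lemma~\ref{lem:primitive} applies to the components as in the proof of Proposition~\ref{prop:bc}.
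\end{proof}

We finish with three uniform statements. Recall that an $\aleph_0$-categorical structure $\mathbb A$ is \emph{smoothly approximable} if it is the union of a chain of finite subsets $X_i$ with the following property: tuples in $X_i$ which are conjugate under $\operatorname{Aut}\mathbb A$ are conjugate under the setwise stabilizer of $X_i$. For the analogue of (b) in characteristic zero, and the approximation argument used here, see \cite{YBK}.

\begin{corollary}\label{cor:uniform}
For every $\ell$ there are a number $c$ and a function $g$ such that the following hold for all primes $p>c$ and all fields $k$ of characteristic $p$.
\begin{enumerate}
\item If a group has at most $\ell$ orbits on $X^4$, with $X$ finite, then $\len k[X^n]\le g(n)$.
\item If $\mathbb A$ is smoothly approximable with at most $\ell$ orbits on $\mathbb A^4$, then the permutation module $k[\mathbb A^n]$ of $\operatorname{Aut}\mathbb A$ has length at most $g(n)$.
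\item If $\chi$ is a complex character of a finite group with $\langle\chi^4,\chi^4\rangle\le\ell$, then $\chi^a\bar\chi^b$ has at most $g(a+b)$ irreducible constituents modulo $p$, counted with multiplicity.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We may assume that $k$ is algebraically closed. Take $c$ from Theorem~\ref{thm:KLM}. Then no sequence of such groups has a bad component, so Corollary~\ref{cor:perm} applies to every sequence.

(b) A finite strictly increasing chain of submodules stays strictly increasing when it is intersected with $k[X_i^n]$ for large $i$. Now use (a).

(c) Consider a sequence of complex representations with such characters. It is constructible by Proposition~\ref{prop:bc}, and the kind \textbf{E2} does not occur. The finite fields in its geometries come from Theorem~\ref{thm:KLM} and Lemma~\ref{lem:crossW}, so their orders are at most a number $c$ depending only on $\ell$. Reduction modulo $p$ respects $\prec$, induction, tensor products and monomial modules. So the reductions modulo any primes $p>c$ form a constructible sequence, and Proposition~\ref{prop:ca} applies.
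\end{proof}

\begin{remark}
The module $V\otimes V\otimes V^*\otimes V^*$ in Theorem~\ref{thm:uniform} cannot be replaced by a shorter tensor, nor by a pure power of $V$. To see this, let $P$ act on $X$, let $s\ne p$ be a large prime, and let $V=k^X$ be the monomial representation of $\mu_s^X\rtimes P$.

\emph{(1)} Take $p=0$ and $P=\PGL_2(\FF_q)$ acting on the projective line, with $q$ unbounded. By triple transitivity, all tensors with three factors have bounded length. With four factors, the cross ratio gives unboundedly many orbits of weights of $\mu_s^X$.

\emph{(2)} Take $p>0$ constant and $P=\GL_d(\FF_p)$ acting on $X=\FF_p^d$. For constant $n<s$, the module $V^{\otimes n}$ has boundedly many orbits of weights, and its weight spaces have dimension at most $n!$. So it has bounded length. But $V\otimes V^*$ contains $k[X]$, whose filtration by polynomial degree has unbounded length.
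\end{remark}

\end{document}
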